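\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{construction}{Construction}

\newcommand{\M}{\mathcal{M}}
\newcommand{\mgn}{\mathcal{M}_{g,n}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\NN}{\mathcal{N}}

\begin{document}
\title{The Cohomology of Moduli of Curves is of Tate Type below the Genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $H^k(\mgn,\V_\lambda)$ is of Tate type for all $k\leq g-1$, all $n$ and all symplectic local systems $\V_\lambda$. Homological stability gives this for $k$ up to about $2g/3$ with constant coefficients, and up to about $g/4$ uniformly in $\lambda$. It follows that the orbifold cohomology of $\mgn$ has only classes of Hodge type $(p,p)$ in degrees at most $g-1$, and that all moments of point counts of genus $g$ curves over $\mathbb{F}_q$ are polynomial in $q$, up to an error that saves a factor $q^{g/2}$.
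\end{abstract}

\maketitle

\section{Introduction}

The rational cohomology of the moduli space $\mgn$ of smooth $n$-pointed curves of genus $g$ is well understood when the degree is small compared to the genus. Harer's stability theorem \cite{harer}, with the improvements surveyed in \cite{wahl}, and the theorems of Madsen--Weiss \cite{mw} and Looijenga \cite{looijenga} show that
\begin{equation}\label{stable}
\Q[\kappa_1,\kappa_2,\ldots,\psi_1,\ldots,\psi_n]\to H^*(\mgn,\Q)
\end{equation}
is an isomorphism in degrees $k$ with $3k+2\leq 2g$. The cohomology of the symplectic local systems $\V_\lambda$ also stabilizes, and its stable value is described by tautological classes \cite{looijenga}. Here the classical stable range shrinks as $\lambda$ grows. Miller, Patzt, Petersen and Randal-Williams \cite{mppr} found a range, roughly $k\leq g/4$, that does not depend on $\lambda$.

In high degrees the picture is very different. Motives of modular forms appear, and the number of $\mathbb{F}_q$-points of $\M_g$ is not a polynomial in $q$ for any $g\geq 9$ \cite{clpw}. A basic question is how far beyond the stable range one must go to meet such classes.

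Orbifold cohomology leads to the same question. By bounding the ages of the twisted sectors, Pagani \cite{pagani} proved that
\begin{equation}\label{orb}
H^k_{orb}(\mgn,\Q)=H^k(\mgn,\Q)\quad\textrm{if } k<g-2+n.
\end{equation}
But \eqref{stable} says nothing about these groups once $k$ exceeds $2g/3$.

Our main result is Theorem \ref{main}: for all $n$ and $\lambda$,
\begin{equation}\label{intro}
H^k(\mgn,\V_\lambda)\ \textrm{ is of Tate type if }\ k\leq g-1.
\end{equation}
This means that all its composition factors, as a Galois representation, are powers of the cyclotomic character. So no cusp form, and no other non-Tate motive, occurs below the genus, although for large $g$ there is unstable cohomology in this range. For $n\leq 2$, the range in \eqref{intro} contains the whole range of \eqref{orb}. We deduce a statement on orbifold Hodge numbers (Corollary \ref{hodge}), and a polynomial expansion for the moments of point counts of curves (Corollary \ref{count}), whose first terms were studied in \cite{bhlr}. We do not compute the Betti numbers in the range \eqref{intro}, and we do not prove that the classes are tautological.

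Let us mention the closest results outside the stable range. Galatius, Kupers and Randal-Williams \cite{gkr} proved a secondary stability theorem, of rational slope $4/5$, which compares unstable groups with each other. Canning, Larson and Payne \cite{clp} study the motives in $H^k(\overline{\M}_{g,n})$ for $k\leq 15$. Gaifullin \cite{gaifullin} has recently shown that the homology of the Torelli group is finitely generated in degrees at most $g-2$. We use none of these results.

The proof uses Harer's complex of cut systems, whose spectral sequence carries a Galois action. We discard the Tate part and look at a remaining class of minimum degree. The naive induction then fails by exactly one degree. We recover this degree in Lemma \ref{key}, by replacing one curve of a cut system with another curve on the same handle. This is the elementary move of Hatcher and Thurston \cite{ht}. Here it forces a class that is alternating in two handles to be also symmetric in them.

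\section{Cut systems and their Galois representations}

We fix a prime $\ell$ and set $\Lambda:=\overline{\Q}_\ell$. All stacks and sheaves are defined over $\Q$. Cohomology is taken over $\overline{\Q}$, and it is identified with the cohomology of the complex points. A representation of $\mathrm{Gal}(\overline{\Q}/\Q)$ is \emph{of Tate type} if all its composition factors have the form $\Lambda(j)$.

Let $\V$ be the local system on $\M_{h,n}$ with fibre $H^1(C,\Lambda)$. A partition $\lambda$ with at most $h$ parts determines an irreducible representation $V_\lambda$ of $\Sp_{2h}$, and a summand $\V_\lambda$ of $\V^{\otimes|\lambda|}$. By a \emph{torus bundle} over $\M_{h,n}$ we mean a fibre product, possibly empty, of $\mathbb{G}_m$-torsors. A lisse sheaf on a torus bundle is \emph{symplectic} if all its composition factors are pull-backs of sheaves $\V_\lambda(j)$. Symplectic sheaves are closed under subquotients, extensions and tensor products.

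\begin{proposition}\label{leray}
Let $\F$ be a symplectic sheaf on a torus bundle $L$ over $\M_{h,n}$, with $n\geq1$. If $h=0$, then $H^*(L,\F)$ is of Tate type. If $h\geq1$ and $f\colon L\to\M_{h,1}$ is the projection, then all the sheaves $R^if_*\F$ are symplectic.
\end{proposition}

\begin{proof}
The projection to $\M_{h,1}$, or to the point $\M_{0,3}$ if $h=0$, is a composition of $\mathbb{G}_m$-torsors and of forgetful maps $\M_{h,m+1}\to\M_{h,m}$. It is enough to show that the higher direct images along one such map $u$ preserve symplectic sheaves. By d\'evissage and the projection formula, we may assume that the sheaf is $\Lambda$. Then $R^0u_*\Lambda=\Lambda$, and $R^iu_*\Lambda=0$ for $i\geq2$. Finally, $R^1u_*\Lambda$ is $\Lambda(-1)$ for a torsor, and an extension of $\Lambda(-1)^{m-1}$ by $\V$ for a forgetful map.
\end{proof}

\begin{construction}\label{nontate}
Choose a Levi subgroup of the pro-algebraic group attached to the category of continuous finite-dimensional Galois representations over $\Lambda$ (see \cite{hm}). Under this subgroup, every Galois representation $A$ splits as the sum of its composition factors. Let $NA\subseteq A$ be the sum of the isotypic components other than those of the $\Lambda(j)$. The functor $N$ is exact, and $NA=0$ if and only if $A$ is of Tate type. If $B$ is of Tate type, then $N(A\otimes B)=NA\otimes B$.

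For $h\geq1$, let $\Gamma_{h,1}$ be the orbifold fundamental group of $\M_{h,1}(\mathbb{C})$. For a finite-dimensional algebraic representation $W$ of $\Sp_{2h}$, we set
\begin{displaymath}
\NN^q_h(W):=\bigoplus_\lambda NH^q(\M_{h,1},\V_\lambda)\otimes\Hom_{\Sp_{2h}}(V_\lambda,W)\ \subseteq\ H^q(\Gamma_{h,1},W).
\end{displaymath}
This is an exact functor of $W$. If $\F$ is a symplectic sheaf on $\M_{h,1}$ with geometric monodromy representation $W$, then $\F$ is a sum of sheaves $\V_\lambda\otimes B_\lambda$ with each $B_\lambda$ of Tate type. Therefore
\begin{equation}\label{independent}
NH^q(\M_{h,1},\F)=\NN_h^q(W).
\end{equation}
\end{construction}

\begin{construction}\label{cut}
By a \emph{surface} we mean a compact connected oriented surface $S$ of genus $g\geq1$, with $r\geq0$ boundary components and one interior marked point. Its mapping class group $\Gamma(S)$ fixes the marked point, and fixes the boundary pointwise. It acts on the first homology $H$, with coefficients in $\Lambda$, of the surface with its boundary capped by discs. Let $V$ be a finite-dimensional algebraic representation of $\Sp(H)$.

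A \emph{cut system} of length $p$ is a sequence $c=(a_1,\ldots,a_p)$ of disjoint simple closed curves with connected complement, avoiding the marked point and taken up to isotopy. The group $\Gamma(S)$ is transitive on the cut systems of length $p$. Let $\Gamma_c$ be the subgroup that preserves each $a_i$ together with its orientation. Throughout the paper we write
\begin{displaymath}
h:=g-p.
\end{displaymath}
If $h\geq1$, cutting along $c$ and capping all boundary circles defines a surjection $\Gamma_c\to\Gamma_{h,1}$. Let $A_c\subseteq H$ be the span of the $a_i$, and let $U_c\subseteq\Sp(H)$ be the unipotent group that acts trivially on $A_c$ and on $A_c^\perp/A_c$. The invariants $V^{U_c}$ form a representation of $\Sp(A_c^\perp/A_c)=\Sp_{2h}$.

Let $C^p(S,V)$ be the space of alternating $V$-valued functions on the cut systems of length $p$, so that $C^0(S,V)=V$. These spaces form the augmented cochain complex of the simplicial complex of cut systems. The hypercohomology of $\Gamma(S)$ with coefficients in this complex has a spectral sequence
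\begin{equation}\label{ss}
E_1^{p,q}(S,V)=H^q(\Gamma(S),C^p(S,V))=\left(H^q(\Gamma_c,V)\otimes\mathrm{sgn}\right)^{W_p}.
\end{equation}
Here $W_p=(\mathbb{Z}/2)^p\rtimes S_p$ reverses and permutes the curves, $\mathrm{sgn}$ is the sign character of $S_p$, and the second equality is Shapiro's lemma. For $y\in E_1^{p,q}$ we write $y_c\in H^q(\Gamma_c,V)$ for its value at $c$. It determines $y$, it is alternating in $c$, and $y_{\gamma c}=\gamma\cdot y_c$ for $\gamma\in\Gamma(S)$.
\end{construction}

The next proposition collects the standard facts that we need.

\begin{proposition}\label{facts}
In the situation of Construction \ref{cut}, the following hold.
\begin{enumerate}
\item $E_\infty^{p,q}(S,V)=0$ for $p+q\leq g-1$.
\item The spectral sequence \eqref{ss} is one of Galois representations. The action on $E_1^{p,q}$ comes from an identification $H^q(\Gamma_c,V)=H^q(L_p,\F_p)$, where $L_p$ is a torus bundle over $\M_{h,1+r+2p}$ with fundamental group $\Gamma_c$, and $\F_p$ is a symplectic sheaf with monodromy representation $V$.
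\item If $h\geq1$, the projection $f\colon L_p\to\M_{h,1}$ induces the surjection $\Gamma_c\to\Gamma_{h,1}$, and $f_*\F_p$ has geometric monodromy representation $V^{U_c}$.
\end{enumerate}
\end{proposition}

\begin{proof}
The complex of cut systems is $(g-2)$-connected \cite[Theorem 1.1]{harer}. Hence $C^\bullet(S,V)$ is exact in degrees at most $g-1$, and (1) follows.

Let $L_0$ be the torus bundle over $\M_{g,1+r}$ of nonzero tangent vectors at the last $r$ points. It is an orbifold $K(\Gamma(S),1)$. Decomposing $V$ into irreducibles, we realize it as a sum $\F_0$ of sheaves $\V_\lambda$ on $L_0$. Let $X$ be the extension of $L_0$ over the open locus of irreducible curves in $\overline{\M}_{g,1+r}$, and let $j\colon L_0\to X$ be the inclusion. Its complement is a normal crossing divisor.

Let $\xi_p\colon X_p\to X$ be the finite map that glues $p$ pairs of points on an irreducible curve of arithmetic genus $h$. Set $\mathcal{C}^p:=(\xi_{p*}\Lambda\otimes\mathrm{sgn})^{W_p}$. The stalk of $\mathcal{C}^p$ at a curve is the $p$-th exterior power of the vector space spanned by its nodes, so $\mathcal{C}^\bullet$ is a resolution of $j_!\Lambda$. Filtering $Rj_*\F_0\otimes\mathcal{C}^\bullet$ by $p$, we obtain a spectral sequence of Galois representations, with first page
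\begin{equation}\label{algss}
\left(H^q(X_p,\xi_p^*Rj_*\F_0)\otimes\mathrm{sgn}\right)^{W_p}.
\end{equation}

To compare it with \eqref{ss}, let $\tau\colon\widetilde{X}\to X(\mathbb{C})$ be the real oriented blow-up of the boundary. The local system $\F_0$ extends to $\widetilde{X}$, and $Rj_*\F_0=R\tau_*\F_0$. By the projection formula, our filtered complex has the same cohomology as $\F_0\otimes\tau^*\mathcal{C}^\bullet$. The universal cover of $\widetilde{X}$ is the part of Harvey's bordification of Teichm\"uller space \cite{harvey} where only cut systems are pinched. It has one contractible closed face for each unordered cut system, including the empty one. On this cover, $\mathcal{C}^p$ becomes the sum of the constant sheaves on the faces of codimension $p$. So the cohomology of the cover with coefficients in $\F_0\otimes\mathcal{C}^p$ is $C^p(S,V)$, in degree zero. The two spectral sequences therefore agree.

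Let $X_p^\circ\subseteq X_p$ be the locus of smooth curves. Since the boundary has normal crossings, $\xi_p^*Rj_*\F_0$ is the derived direct image of its restriction to $X_p^\circ$. Let $L_p\to X_p^\circ$ be the torus bundle of nonzero smoothing parameters at the $p$ nodes, and let $\F_p$ be the specialization of $\F_0$ to $L_p$ (see \cite[\S15]{deligne2}). The restriction of $\xi_p^*Rj_*\F_0$ to $X_p^\circ$ is the derived direct image of $\F_p$. Thus the cohomology group in \eqref{algss} is $H^q(L_p,\F_p)$. Specialization is an exact tensor functor, and by Picard--Lefschetz theory the specialization of $\V$ has a filtration with quotients $\Lambda^p$, $\V$ and $\Lambda(-1)^p$. Hence $\F_p$ is symplectic, which proves (2).

For (3), the map $f$ normalizes the curve and forgets all points but the first, so it induces the stated surjection. Let $K$ be its kernel. The monodromy representation of $f_*\F_p$ is $V^K$, and $K$ maps to $U_c$. We must show that the image is Zariski dense. The group $K$ contains the Dehn twists along curves of classes $a_i$ and $a_i+a_j$ that bound unmarked discs after capping. These generate a dense subgroup of $\mathrm{Sym}^2A_c\subseteq U_c$. If $x$ is a curve disjoint from $c$ and $x'$ is a band sum of $x$ with $a_i$, then the twists along $x$ and $x'$ have the same image in $\Gamma_{h,1}$. The quotients of such pairs of twists span $U_c/\mathrm{Sym}^2A_c=(A_c^\perp/A_c)\otimes A_c$.
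\end{proof}

\section{The non-Tate classes of minimum degree}

We can now state our main result. We assume $g\geq1$ and $2g-2+n>0$.

\begin{theorem}\label{main}
Let $\F$ be a symplectic sheaf on $\mgn$, for example $\F=\V_\lambda$. Then $H^k(\mgn,\F)$ is of Tate type for every $k\leq g-1$.
\end{theorem}

Before proving it, we draw two consequences.

\begin{corollary}\label{hodge}
For $k\leq g-1$, the Hodge numbers $h^{p,q}$ of $H^k(\mgn,\Q)$ and of $H^k_{orb}(\mgn,\Q)$ vanish for $p\neq q$.
\end{corollary}

\begin{proof}
The weight $w$ graded piece of $H^k(\mgn)$ is a cohomology group of the Gysin complex of the boundary strata of $\overline{\M}_{g,n}$. The normalized strata are quotients of smooth projective varieties by finite groups \cite{bp}. The Hodge--Tate decomposition \cite{faltings} therefore applies to this complex, and identifies the Hodge numbers of the graded piece with the multiplicities of its Hodge--Tate weights. By Theorem \ref{main}, its only possible composition factor is $\Lambda(-w/2)$, so it has type $(w/2,w/2)$.

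By \cite[Theorem 1]{pagani}, a twisted sector $Y$ has age $a(Y)\geq(g-2+n)/2$, with equality only for the hyperelliptic sector. In degrees at most $g-1$ it can thus contribute only $H^0(Y)$, which has type $(a(Y),a(Y))$, or $H^1(Y)$ if $n=0$ and $Y$ is hyperelliptic. The latter group is $H^1(\M_{0,2g+2})^{S_{2g+2}}=0$.
\end{proof}

\begin{corollary}\label{count}
For each $g$, $n$ and $\lambda$ there is a polynomial $P\in\mathbb{Z}[t]$ such that, as $q$ ranges over all prime powers,
\begin{displaymath}
\sum_{x\in\mgn(\mathbb{F}_q)}\frac{\Tr(\mathrm{Frob}_q\mid\V_{\lambda,x})}{|\Aut x|}=P(q)+O\left(q^{3g-3+n+\frac{|\lambda|-g}{2}}\right).
\end{displaymath}
\end{corollary}

\begin{proof}
Set $d=3g-3+n$, and suppose first that $q$ is prime to $\ell$. The sum is the alternating trace of Frobenius on $H^*_c(\mgn,\V_\lambda)$ over $\overline{\mathbb{F}}_q$ \cite{behrend}. These groups agree with those over $\overline{\Q}$, because $\overline{\M}_{g,n}$ is smooth and proper over $\mathbb{Z}$ with relative normal crossing boundary, and $\V_\lambda$ is tame. For $k\leq g-1$, the group $H_c^{2d-k}$ is of Tate type, by Theorem \ref{main} and Poincar\'e duality. For $k\geq g$, its weights are at most $2d-g+|\lambda|$ by \cite{deligne1}. This gives the formula, any negative powers of $q$ being absorbed in the error term. A second choice of $\ell$ covers the remaining $q$, and the two polynomials necessarily agree up to the error term.
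\end{proof}

We prove Theorem \ref{main} by induction on the degree. Fix $k\geq1$, and assume until the end of the proof that
\begin{equation}\label{hyp}
NH^q(\M_{h,1},\V_\lambda)=0\quad\textrm{for all } h\geq 1,\ \textrm{all }\lambda,\ \textrm{and all } q<\min(k,h).
\end{equation}
This holds for $k=1$, since $H^0$ is $\Lambda$ or $0$. By d\'evissage, \eqref{hyp} extends to all symplectic sheaves on $\M_{h,1}$. Its first consequence is the following.

\begin{lemma}\label{edge}
Let $c$ be a cut system of length $p\geq0$ on a surface of genus $g$. Then $NH^q(\Gamma_c,V)=0$ if $h=0$ or if $q<\min(k,h)$. If $h\geq1$ and $q=\min(k,h)$, inflation along $\Gamma_c\to\Gamma_{h,1}$ is an isomorphism
\begin{equation}\label{inflation}
\NN_h^q(V^{U_c})\to NH^q(\Gamma_c,V).
\end{equation}
\end{lemma}

\begin{proof}
The case $h=0$ is in Proposition \ref{leray}. If $h\geq1$, apply $N$ to the Leray spectral sequence of $f\colon L_p\to\M_{h,1}$. By Proposition \ref{leray} and \eqref{hyp}, the groups $NH^i(\M_{h,1},R^jf_*\F_p)$ vanish for $i<\min(k,h)$. So nothing is left in total degree less than $\min(k,h)$. In total degree $\min(k,h)$ only the term with $j=0$ is left, and no nonzero differential reaches it. We identify this term by Proposition \ref{facts}(3) and \eqref{independent}.
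\end{proof}

We now introduce some notation. A \emph{handle} for a curve $a_i$ of $c$ is a one-holed torus $T\subset S$ that contains $a_i$ and avoids the other curves and the marked point. Removing $T$ from $S$ leaves a surface $S'$ of genus $g-1$, with the cut system $c'$ formed by the other curves. The group $\Gamma_{c'}\subseteq\Gamma(S')$ maps to $\Gamma_c$, and we write $\res$ for the induced map on cohomology. We have $H=H_1(T)\oplus H'$, and on $S'$ we regard $V$ as a representation of $\Sp(H')$.

The mapping class group $\Gamma(T)$ has Zariski dense image in $\SL(T):=\SL(H_1(T))$. It commutes with $\Gamma(S')$, so it acts on $H^*(\Gamma_{c'},V)$ through the coefficients.

\begin{lemma}\label{handle}
Let $p,h\geq1$ and $q=\min(k,h)$. Let $z\in NH^q(\Gamma_c,V)$ be the inflation of $\bar z\in\NN_h^q(V^{U_c})$, and let $T$ be a handle for a curve of $c$. Then
\begin{displaymath}
(1-s)\res z\in NH^q(\Gamma_{c'},V)\quad\textrm{for all } s\in\Gamma(T).
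\end{displaymath}
If all these classes vanish, then $\bar z\in\NN^q_h(V^{U_c}\cap V^{\SL(T)})$.
\end{lemma}

\begin{proof}
After cutting and capping, $T$ becomes a disc. So $(S,c)$ and $(S',c')$ give the same closed surface of genus $h$, and the map $\Gamma_{c'}\to\Gamma_c$ commutes with the two surjections to $\Gamma_{h,1}$. We have $U_{c'}\subseteq U_c$, and $s$ commutes with $\Sp(H')$. Hence
\begin{displaymath}
1-s\colon V^{U_c}\to V^{U_{c'}}
\end{displaymath}
is a map of representations of $\Sp_{2h}$, and $(1-s)\res z$ is the inflation of $(1-s)\bar z\in\NN_h^q(V^{U_{c'}})$. Now apply Lemma \ref{edge} to $(S',c')$. It gives the first claim, and it shows that $(1-s)\res z=0$ implies $(1-s)\bar z=0$. The common kernel of the maps $1-s$ is $V^{U_c}\cap V^{\SL(T)}$, and finitely many $s$ suffice to cut it out. The second claim follows because $\NN_h^q$ is exact.
\end{proof}

By Lemma \ref{edge}, in the rows $q<k$ the groups $NE_1^{p,q}$ vanish below the diagonal $p+q=g$. On the diagonal they need not vanish. The next lemma shows that they receive no differentials. Let $B^{p,q}(S,V)\subseteq E_1^{p,q}(S,V)$ be the Galois subrepresentation of the classes that become boundaries on some page.

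\begin{lemma}\label{key}
For every surface $S$ of genus $g$, every $V$, and every $p$ with $h=g-p<k$, we have $NB^{p,h}(S,V)=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{edge} we may assume $h\geq1$. We argue by induction on $g$, for all numbers of boundary components at once.

Suppose $g\leq k$. A differential that arrives in position $(p,h)$ starts in a position $(p',q')$ with $p'+q'=g-1$. Then $q'<\min(k,g-p')$, so $NE_1^{p',q'}=0$ by Lemma \ref{edge}, and the claim follows.

Suppose $g>k$, so that $p\geq2$. Take $y\in NB^{p,h}(S,V)$ and a cut system $c=(a_1,\ldots,a_p)$. By Lemma \ref{edge}, $y_c$ is the inflation of a unique class $\bar y\in\NN_h^h(V^{U_c})$. Choose disjoint handles $T_1$ and $T_2$ for $a_1$ and $a_2$, and let $S'$ be the complement of $T_1$. For $s\in\Gamma(T_1)$, define $\varphi_s\colon C^m(S,V)\to C^{m-1}(S',V)$ by
\begin{displaymath}
(\varphi_sF)(b_2,\ldots,b_m):=F(a_1,b_2,\ldots,b_m)-F(sa_1,b_2,\ldots,b_m).
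\end{displaymath}
This map is $\Gamma(S')$-equivariant. It anticommutes with the simplicial differential, because the two terms that omit the first curve cancel. Together with restriction from $\Gamma(S)$ to $\Gamma(S')$, it therefore induces, up to signs, a map of spectral sequences that lowers $p$ by one. In particular $\varphi_sy\in B^{p-1,h}(S',V)$.

We do not claim that $\varphi_s$ is Galois equivariant. However, $s$ fixes $a_2,\ldots,a_p$, so
\begin{displaymath}
(\varphi_sy)_{c'}=\res y_c-\res y_{sc}=(1-s)\res y_c,
\end{displaymath}
and this class lies in the $N$-part by Lemma \ref{handle}. Thus $\varphi_sy$ belongs to $NB^{p-1,h}(S',V)$, which is zero by induction. By Lemma \ref{handle} again, $\bar y\in\NN_h^h(V^{U_c}\cap V^{\SL(T_1)})$. The same argument applies to $T_2$, so
\begin{displaymath}
\bar y\in\NN_h^h(W),\quad\textrm{where } W:=V^{U_c}\cap V^{\SL(T_1)}\cap V^{\SL(T_2)}.
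\end{displaymath}

Let $G:=\Sp(H_1(T_1)\oplus H_1(T_2))$. Its Lie algebra is the sum of that of $\SL(T_1)\times\SL(T_2)$ and of the irreducible module $H_1(T_1)\otimes H_1(T_2)$. So $G$ is generated by $\SL(T_1)$, $\SL(T_2)$ and the transvections along $a_1+a_2$. The latter lie in $U_c$, hence $G$ acts trivially on $W$.

Choose a mapping class $t$ that exchanges $(T_1,a_1)$ and $(T_2,a_2)$, supported on a neighbourhood of $T_1$, $T_2$ and an arc joining them that avoids the other curves and the marked point. This neighbourhood becomes a disc after cutting and capping. Hence conjugation by $t$ preserves $\Gamma_c$ and does not change the surjection to $\Gamma_{h,1}$. Moreover $t$ acts on $V$ through $G$, so it acts trivially on $W$. Since $y_c$ is inflated from a class with coefficients in $W$, we get $t\cdot y_c=y_c$. On the other hand, $y$ is alternating, so $t\cdot y_c=y_{tc}=-y_c$. Therefore $y=0$.
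\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
To complete the induction on $k$, we must prove that
\begin{equation}\label{goal}
NH^k(\M_{g,1},\V_\lambda)=0\quad\textrm{for all } g\geq k+1.
\end{equation}
Let $S$ be the closed surface of genus $g\geq k+1$ and let $V=V_\lambda$, so that $E_1^{0,k}=H^k(\M_{g,1},\V_\lambda)$. We claim that
\begin{equation}\label{etwo}
NE_2^{0,k}=0\ \textrm{ if } g\geq k+1,\qquad NE_2^{1,k}=0\ \textrm{ if } g\geq k+2.
\end{equation}
Let $p\in\{0,1\}$ with $p+k\leq g-1$. For $m\geq2$, no differential $d_m$ arrives in position $(p,k)$. The differential $d_m$ that leaves this position arrives in the row $k-m+1<k$, in total degree $p+k+1\leq g$. It vanishes on the $N$-part: by Lemma \ref{edge} if this total degree is less than $g$, and by Lemma \ref{key} if it equals $g$. Hence $NE_2^{p,k}=NE_\infty^{p,k}$, which is zero by Proposition \ref{facts}(1). This proves \eqref{etwo}.

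We start with the case $\lambda\neq0$. Take $x\in NH^k(\M_{g,1},\V_\lambda)$ and a cut system $c=(a_1)$, with a handle $T$. Let $z=(d_1x)_c$ be the restriction of $x$ to $\Gamma_c$. Since $k\leq g-1$, the class $z$ is the inflation of some $\bar z\in\NN^k_{g-1}(V^{U_c})$. The class $\res z$ is the restriction of $x$ to $\Gamma(S')$. It is invariant under $\Gamma(T)$, because $\Gamma(T)$ centralizes $\Gamma(S')$ and $\Gamma(S)$ acts trivially on its own cohomology. By Lemma \ref{handle},
\begin{displaymath}
\bar z\in\NN^k_{g-1}(V^{U_c}\cap V^{\SL(T)}).
\end{displaymath}
The group generated by $U_c$ and $\SL(T)$ contains the unipotent radicals of two opposite proper parabolic subgroups, so it is all of $\Sp(H)$. It has no invariants in $V_\lambda$, hence $z=0$. Then $d_1x=0$, and $x=0$ by \eqref{etwo}.

We are left with constant coefficients. Suppose $g\geq k+2$. For $p\leq2$ we have $k\leq g-p$, so Lemma \ref{edge} gives
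\begin{displaymath}
NH^k(\Gamma_c,\Lambda)=NH^k(\M_{g-p,1},\Lambda).
\end{displaymath}
The group $W_p$ acts trivially here, because the projection $L_p\to\M_{g-p,1}$ is $W_p$-invariant. By \eqref{ss}, it follows that $NE_1^{1,k}=NH^k(\M_{g-1,1},\Lambda)$ and that $NE_1^{2,k}=0$. Now \eqref{etwo} says that
\begin{displaymath}
d_1\colon NH^k(\M_{g,1},\Lambda)\to NH^k(\M_{g-1,1},\Lambda)
\end{displaymath}
is an isomorphism. So the dimension of $NH^k(\M_{g,1},\Lambda)$ is the same for all $g\geq k+1$. For large $g$, the group $H^k(\M_{g,1},\Lambda)$ is spanned by monomials in the $\kappa$ and $\psi$ classes, by \eqref{stable}. These are classes of algebraic cycles defined over $\Q$, so this dimension is zero. This proves \eqref{goal}.

By induction on $k$ and d\'evissage, the theorem holds for $n=1$. For $n>1$ it follows from Proposition \ref{leray} and the Leray spectral sequence of $\mgn\to\M_{g,1}$. For $n=0$, let $\pi\colon\M_{g,1}\to\M_g$ be the universal curve. The pull-back $\pi^*$ is injective on cohomology with coefficients in $\F$, because $\pi_*(\psi_1\cdot\pi^*x)=(2g-2)x$. So this case also follows from the case $n=1$.
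\end{proof}

We end with three remarks.

\begin{remark}
The bound is sharp for $g=1$, since $H^1(\M_{1,1},\V_{10})$ contains the Galois representation of the cusp form of weight $12$. We do not know the first degree in which a non-Tate class occurs for large $g$, and it may well be larger than $g$.
\end{remark}

\begin{remark}
The kernel of $H^k(\overline{\M}_{g,n})\to H^k(\mgn)$ consists of classes pushed forward from the boundary divisors. By Theorem \ref{main}, for $k\leq g-1$ every non-Tate composition factor of $H^k(\overline{\M}_{g,n})$ therefore comes from the boundary.
\end{remark}

\begin{remark}
It is natural to ask whether $H^k(\M_g,\Q)$ is pure, or even tautological, for $k\leq g-1$. Our proof does not show this. It needs a property that is preserved by the operations of Proposition \ref{leray}. Being of Tate type is such a property, but purity is not, because $H^1(\mathbb{G}_m)$ has weight $2$.
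\end{remark}

\end{document}
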